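\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\Cext{C^{\mathrm{ext}}}
\newcommand\bs{\bar{s}}
\newcommand\avg[1]{\langle\!\langle #1 \rangle\!\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mix}{mix}
\DeclareMathOperator{\err}{err}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Correlated Equilibria of Repeated Games with Signals]{Universality and Undecidability of Correlated Equilibrium Payoffs in Repeated Games with Signals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

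\begin{abstract}
We study the correlated equilibrium payoffs of undiscounted repeated games with complete information and imperfect monitoring. For two players and deterministic signals, Lehrer described this set by linear inequalities in the one-shot game. Renault and Tomala described the communication equilibrium payoffs for any number of players. We show that no such description exists for correlated equilibria with three or more players. For $n\ge3$, a subset of $\R^n$ is the set of correlated equilibrium payoffs of a finite repeated game with deterministic signals if and only if it is nonempty, compact and convex. The construction is effective. For three-player games with integer payoffs, no algorithm can tell whether the set is a single point or a full cube, and the best equilibrium payoff of a player can be a noncomputable number. The results hold for both normal-form and extensive-form correlation.
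\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine which sets can arise as the correlated equilibrium payoffs of a \emph{repeated game with signals}. In such a game a known finite one-shot game is played over and over, and after each stage every player receives a private signal about the actions just chosen. A central aim of the theory is to extend the Folk Theorem to this setting, that is, to express the long-run equilibrium payoffs in terms of the one-shot game and its signal functions.

Correlation has been the most successful route to this aim. Lehrer \cite{Lehrer} characterized the correlated equilibrium payoffs of two-player games with deterministic signals. They form a polytope that can be found by linear programming. His result was extended to random signals in \cite{HillasLiu,MSZ}. For any number of players, Renault and Tomala \cite{RT04} characterized the larger set of \emph{communication} equilibrium payoffs, for which a mediator collects private reports after each stage. Their formula gives a semialgebraic set. The case between these two theorems, correlated equilibria with three or more players, has remained open; see \cite{RT11} for a survey of the area.

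Our main result, Theorem \ref{thm:main}, shows that this case admits no formula of the same kind. It implies that for $n\ge 3$ the sets of correlated equilibrium payoffs are exactly the nonempty compact convex subsets of $\R^n$. The game can be computed from an algorithm that lists half-spaces defining the set, and it then has integer payoffs. It follows that the correlated equilibrium payoffs of a three-player game cannot be computed or approximated, and that it is undecidable whether a mediator achieves more than a correlation device. By Lehrer's theorem the number three cannot be lowered.

The result is related to two lines of earlier work. The first asks which sets are equilibrium sets. In one-shot games the correlated equilibrium payoff sets are exactly the polytopes \cite{LSV}, and universality theorems for Nash equilibria produce semialgebraic sets \cite{Datta,VigeralViossat}. The second concerns undecidability under imperfect information, for instance in partially observed decision processes \cite{MHC} and in distributed synthesis \cite{PnueliRosner}. Those models have a moving state that stores a computation. Our games have no state, and the computation is stored in the frequencies with which one player uses her actions.

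Several ingredients of the proof come from elsewhere. We run counter machines \cite{Minsky} by piecewise affine maps, as in \cite{KCG,Moore}. We pass constraints along a chain of situations that two observers alternately cannot distinguish. This idea goes back at least to the electronic mail game \cite{Rubinstein}, and Berwanger and van den Bogaard \cite{BvdB} used it to encode computations. We estimate frequencies at a random time scale, following Drucker \cite{Drucker} and the local repetition lemma of Feige, Koren and Tennenholtz \cite{FKT}.

The new difficulty is convexity. A deviating player can mix any two of her deviations, and payoffs are linear in the mixture, so the steps of a computation cannot be kept apart. We deal with this in two ways. The observers are forced to announce what they see by \emph{two} deviations, one testing a first moment and the other a second moment. These tests are rigid on the true computation but can still be passed at every mixture. The announcements then impose a cost on the deviator that is proportional to the amount of mixing, and this cost pays for all the errors that mixing creates.

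Section \ref{sec:model} recalls the model and the equilibrium concepts. Section \ref{sec:game} builds the game associated with a convex set. Section \ref{sec:analysis} identifies its equilibrium payoffs and ends with Theorem \ref{thm:main}. Section \ref{sec:consequences} derives the classification, the undecidability results and some examples, and Section \ref{sec:conclusion} lists questions that remain.

\section{Repeated Games with Correlation Devices}\label{sec:model}

\subsection{The Repeated Game}
A game $G$ has $n$ players. Player $i$ has a finite action set $A_i$, a payoff function $g_i$ and a signal function $f_i$, both defined on $A=\prod_i A_i$. At each stage $t=1,2,\ldots$ the players choose a profile $a_t\in A$ simultaneously, and player $i$ privately observes $f_i(a_t)$. Players remember their own actions and signals. Payoffs are not announced.

Given weights $\lambda_t\ge0$ with $\sum_t\lambda_t=1$, a strategy profile yields the payoff vector $\sum_t\lambda_t\E[g(a_t)]$. The profile is an \emph{$\eps$-equilibrium for $\lambda$} if no player can raise his payoff by more than $\eps$. The $T$-stage game corresponds to $\lambda_t=1/T$ for $t\le T$.

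\subsection{Devices and Equilibrium Payoffs}
We use the three standard kinds of device \cite{Aumann,Forges,Myerson}. A \emph{correlation device} sends a private message to each player before stage $1$. An \emph{autonomous device} sends private messages before every stage, and their joint law does not depend on the play. A \emph{communication device}, or mediator, also receives a private report from each player after every stage, and its messages may depend on earlier reports. Messages may take values in arbitrary measurable spaces, and strategies are measurable.

\begin{deff}
A vector $x\in\R^n$ is a \emph{uniform equilibrium payoff} for a device if there is a strategy profile whose $T$-stage payoff tends to $x$ and which is an $\eps_T$-equilibrium of the $T$-stage game, with $\eps_T\to0$. We write $C(G)$, $\Cext(G)$ and $M(G)$ for the sets of such payoffs over all correlation, autonomous and communication devices, respectively.
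\end{deff}

Clearly $C(G)\subseteq\Cext(G)\subseteq M(G)$. The elements of these sets are the correlated, extensive-form correlated and communication equilibrium payoffs. The next lemma is standard.

\begin{lemm}\label{lem:convex}
The sets $C(G)$ and $\Cext(G)$ are nonempty, compact and convex.
\end{lemm}

\begin{proof}
Repeating a one-shot equilibrium shows that they are nonempty. They are bounded, and a public lottery before stage $1$ gives convexity. Let $x$ be in the closure of one of them. For each $h$ there are a device of the same kind, a horizon $T_h$, and a $1/h$-equilibrium of the $T_h$-stage game with payoff within $1/h$ of $x$. For $h=1,2,\ldots$ play this equilibrium in $hT_{h+1}$ consecutive blocks. Each block uses an independent copy of the device, and the players ignore the other blocks. A deviator gains at most $1/h$ per stage in such a block. The length of the current block is negligible compared with the elapsed time, so $x$ is a uniform equilibrium payoff.
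\end{proof}

\section{The Game Associated with a Convex Set}\label{sec:game}

From now on $n\ge3$ and $Q=[-1,1]^n$. We write $|\cdot|$ for the $\ell^1$ norm, both for vectors and for differences of probability distributions. We first represent a convex set by a program, and then turn the program into a game.

\subsection{Register Programs}
A program acts on a vector $z\in[0,1]^d$, whose coordinates we call registers.

\begin{deff}\label{def:program}
A \emph{program} consists of integers $d\ge n+1$ and $L\ge4$, an initial state $z^0\in[0,1]^d$ and, for each \emph{label} $\ell\in\Lambda=\{1,\ldots,L-2\}\cup\{L\}$, an affine map $F_\ell:\R^d\to\R^d$ and a set $S(\ell)\subseteq\Lambda\setminus\{L\}$ of successors. We require the following.
\begin{enumerate}
\item[(i)] $F_L$ is the constant map $z^0$. Every other map leaves all registers but one unchanged, and replaces that register $z_r$ by one of
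\[
z_r,\quad 0,\quad z_r/2,\quad (1+z_r)/2,\quad z_r/3,\qquad 3z_r,\quad 3z_r-2 .
\]
\item[(ii)] Either $S(\ell)$ is a single label, whose map is of one of the first five types, or $S(\ell)$ is a \emph{test} of a register $r$: it consists of two labels whose maps are $z_r\mapsto 3z_r$ and $z_r\mapsto 3z_r-2$.
\item[(iii)] $1\notin S(L)$, and $\ell'\in S(\ell)$ implies $\ell\notin S(\ell')$.
\end{enumerate}
\end{deff}

The \emph{run} $(\ell_j,z^j)_{j\ge0}$ starts from $(L,z^0)$ and satisfies $\ell_{j+1}\in S(\ell_j)$ and $z^{j+1}=F_{\ell_{j+1}}(z^j)$. At a test of register $r$ it takes the first label if $z^j_r\le1/3$ and the second if $z^j_r\ge2/3$. We consider only programs in which a tested register never lies in $(1/3,2/3)$. The run is then infinite and stays in $[0,1]^d$.

Label $1$ signals that the first $n+1$ registers hold a linear inequality. Put
\[
\chi(z,x)=\sum_{i=1}^n(2z_i-1)x_i-z_{n+1}.
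\]
The program \emph{describes} the set
\begin{equation}\label{eq:K}
K=\{x\in Q:\ \chi(z^j,x)\le0\ \text{ for every } j \text{ with }\ell_j=1\}.
\end{equation}
Call a compact convex set \emph{effective} if it is the intersection of a computable sequence of closed half-spaces with rational coefficients.

\begin{lemm}\label{lem:program}
Let $K$ be closed and convex, with $0\in K\subseteq Q$.
\begin{enumerate}
\item[(a)] $K$ is described by a program. This program can be chosen to depend on $K$ only through one coordinate $\alpha$ of $z^0$.
\item[(b)] If $K$ is effective, it is described by a program with $z^0\in\{0,1\}^d$. This program can be computed from an algorithm listing the half-spaces.
\end{enumerate}
\end{lemm}

\begin{proof}
By strict separation and compactness, $K$ is defined by a sequence of rational inequalities $\langle w,x\rangle\le c$. Each has $c\ge0$ because $0\in K$. After multiplying an inequality by a positive rational, we may assume that its coefficients are dyadic and have absolute value less than $1$. It is then the inequality $\chi(z,x)\le0$ for the dyadic numbers $z_i=(1+w_i)/2$ and $z_{n+1}=c$, which lie in $[0,1)$. A dyadic number is written into a register by setting the register to $0$ and applying $z_r\mapsto(\sigma+z_r)/2$ for its binary digits $\sigma$, from the last to the first.

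Recall that every Turing machine can be effectively simulated by a counter machine, with instructions ``increment'' and ``jump if zero, otherwise decrement'' \cite{Minsky}. Store a counter with value $\nu$ as $3^{-\nu}$ in a further register. An increment is the map $z_r\mapsto z_r/3$. A test of this register leaves it equal to $1$ if $\nu=0$, decrements it otherwise, and branches accordingly. Similarly, an infinite binary input $(\sigma_h)$ is stored as $\alpha=\sum_{h\ge1}2\sigma_h3^{-h}$, and a test of this register reads and deletes the next bit. All tested values lie in the middle-thirds Cantor set.

For (a), encode the inequalities as an infinite binary input, and use a fixed counter machine to decode them one at a time. For (b), let the counter machine compute them and use no input. In both cases the machine writes each inequality into the first $n+1$ registers and then passes once through label $1$, whose map is the identity. Inserting two labels with the identity map before each instruction ensures (ii) and (iii).
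\end{proof}

For the rest of Section \ref{sec:game}, and in Sections \ref{sec:necessity}--\ref{sec:mediator}, we fix a program and the set $K$ that it describes.

\subsection{Signals and Actions}
Players $1$ and $2$ are called \emph{monitors}, and player $3$ is the \emph{sender}. Each remaining player has a single action. Only the monitors receive informative signals, and these depend only on the sender's action.

A monitor's signal belongs to
\[
Y=\{0\}\cup\bigl(\Lambda\times\{0,1\}^d\times\{0,1\}^d\bigr).
\]
We write $y=(\ell(y),u(y),v(y))$, and set $\ell(0)=0$ and $u(0)=v(0)=0$ for the null signal. The means of $u$ and $v$ will represent the registers before and after an instruction. Define $\Psi(y)\in(\R^d)^\Lambda$ by
\[
\Psi_\ell(y)=1_{\{\ell(y)=\ell\}}\bigl(v(y)-F_\ell(u(y))\bigr),\qquad \ell\in\Lambda .
\]
Note that $\Psi(0)=0$ and $|\Psi(y)|\le d+2$.

An action of the sender is a pair $k=(y_1,y_2)\in Y\times Y$, and monitor $i$ then observes $y_i$. Each action has a \emph{source} $s\in\{1,2\}$, and we write $\bs=3-s$ for the other monitor. The set $A_3$ consists of the following three kinds of action.
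\begin{itemize}
\item \emph{Anchors}: $y_s=0$ and $y_{\bs}\ne0$. The \emph{idle} action $o=(0,0)$ also counts as an anchor, with source $1$.
\item \emph{Steps}: $y_s\neq0$, $\ell(y_{\bs})\in S(\ell(y_s))$ and $u(y_{\bs})=v(y_s)$.
\item \emph{Checks}: $\ell(y_s)=1$ and $\ell(y_{\bs})=L$.
\end{itemize}
By Definition \ref{def:program}(iii), and since $L$ is not a successor, the pair $(\ell(y_1),\ell(y_2))$ determines the kind and the source. An anchor or a step \emph{audits} its source. A check audits both monitors.

A monitor may \emph{abstain}, an action denoted by $\perp$. His other actions are the triples
\[
(m,b,\xi)\in\{-1,1\}^n\times\{0,1,\ldots,L\}\times\{-1,1\}^{d|\Lambda|}.
\]
We call $m$ the \emph{proposal}, $b$ the \emph{announcement} and $\xi$ the \emph{bet}. Put $\tau(m,b,\xi)=m$ and $\tau(\perp)=0\in\R^n$. The number $L-1$ can be announced, but it is not the label of any signal.

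\subsection{Payoffs}
Let the monitors play $a_1,a_2$ and let the sender play $k=(y_1,y_2)$. The \emph{penalty} $\pi_i$ of monitor $i$ is $0$ if he abstains. It is also $0$ if $\tau(a_1)=\tau(a_2)$, $b_i=0$ and $k=o$. In all other cases it is $1$. The players other than the sender receive
\[
g_1=\tau_1(a_2)-\pi_1,\qquad g_2=\tau_2(a_1)-\pi_2,\qquad g_i=\tau_i(a_1)\quad(i\ge4).
\]
Thus a monitor's action affects his own payoff only through his penalty.

Set $N=L+d\ge8$ and $B=2400N^4$. The sender receives
\begin{equation}\label{eq:g3}
g_3=\begin{cases}
2 & \text{if }\tau(a_1)\ne\tau(a_2),\\
0 & \text{if both monitors abstain},\\
m_3+\varphi-B\rho & \text{if both monitors propose } m,
\end{cases}
\end{equation}
where
\[
\varphi=\begin{cases}
\ell(y_{\bs})-b_{\bs} & \text{for an anchor},\\
b_{\bs}^2-\ell(y_{\bs})^2 & \text{for a step},\\
\chi(v(y_s),m) & \text{for a check},
\end{cases}
\qquad
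\rho=\sum_{i\text{ audited}}1_{\{b_i\ne\ell(y_i)\}}+\sum_{i=1}^2\langle\xi_i,\Psi(y_i)\rangle .
\]
This defines the game $G$. Observe that $|\varphi|\le N^2$. The state $z^0$ enters only through $\Psi$, so the payoffs are affine in $z^0$. They are integers when $z^0\in\{0,1\}^d$, since $6$ divides $B$.

\begin{rem}
On the equilibrium path the sender will be idle, and the monitors will make a common random proposal whose mean is the desired payoff. By using steps with suitable frequencies, the sender can show one monitor the configuration $j-1$ of the run and the other monitor the configuration $j$. A monitor cannot tell whether he is the source. We will see that the monitors must therefore keep their proposal, and announce the correct label, at every configuration of the run. Checks then test the proposal against each inequality in \eqref{eq:K}.
\end{rem}

\section{Equilibrium Payoffs of the Game}\label{sec:analysis}

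We identify the equilibrium payoffs in stages. Section \ref{sec:necessity} shows that they lie in $K$. Section \ref{sec:oneshot} constructs responses that deter the sender when each monitor knows the law of his own signal. Section \ref{sec:dynamic} removes this assumption, and Section \ref{sec:mediator} treats the mediator.

\subsection{Necessity of the Inequalities}\label{sec:necessity}
The upper bound does not require long horizons. It holds for arbitrary weights.

\begin{prop}\label{prop:upper}
For each $h\ge1$, let $x^h$ be the payoff of an $\eps_h$-equilibrium of $G$ for some autonomous device and some weights. If $\eps_h\to0$ and $x^h\to x$, then $x\in K$. In particular $\Cext(G)\subseteq K$.
\end{prop}

\begin{proof}
Fix a device, weights $\lambda$ and an $\eps$-equilibrium with payoff $\gamma$. For a bounded process $(Z_t)$ write $\avg{Z}=\sum_t\lambda_t\E[Z_t]$, and call $\avg{1_{E_t}}$ the \emph{weight} of a sequence of events $(E_t)$. The constants in $O(\cdot)$ depend only on $G$, and those in $O_j(\cdot)$ only on $G$ and $j$.

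Let $\omega$ collect all messages and all private randomizations. The sender observes nothing else, so her equilibrium action $k_t$ is a function of $\omega$. The action of a monitor at stage $t$ is a function of $\omega$ and of his signals before stage $t$.

\smallskip\noindent\emph{Step 1: the equilibrium path.}
A monitor can abstain at every stage. This removes his penalties and does not change the actions of the others. Hence $\avg{\pi_i}\le\eps$ for $i=1,2$. Call stage $t$ \emph{regular} if both penalties vanish on the equilibrium path. The irregular stages have weight at most $2\eps$.

At a regular stage there are two possibilities. Either both monitors abstain, and we set $m_t=0$, or they make the same proposal $m_t$, both announce $0$, and $k_t=o$. In both cases the payoff vector is $m_t$. Setting $m_t=0$ at irregular stages, we obtain
\begin{equation}\label{eq:path}
\gamma=\avg{m}+O(\eps),\qquad \avg{m}\in Q .
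\end{equation}

\smallskip\noindent\emph{Step 2: three families of deviations.}
Let $U_{t,j}\in\{0,1\}^d$, for $t\ge1$ and $j\ge0$, be random vectors with mean $z^j$, independent of each other and of $\omega$. Put $U_{t,-1}=0$ and
\[
Y_{t,j}=(\ell_j,U_{t,j-1},U_{t,j})\in Y .
\]
Since the maps $F_\ell$ are affine, $\E[\Psi(Y_{t,j})]=0$. In each deviation below the sender plays $k_t$ whenever $k_t\neq o$. When $k_t=o$, she plays the action with source $s$ and signals $(y_s,y_{\bs})$ given by
\[
\begin{array}{lll}
\mathsf{A}(s,j): & (0,\ Y_{t,j}), & j\ge0,\\
\mathsf{S}(s,j): & (Y_{t,j-1},\ Y_{t,j}), & j\ge1,\\
\mathsf{C}(s,j): & (Y_{t,j},\ Y_{t,0}), & \ell_j=1 .
\end{array}
\]
These are an anchor, a step and a check, respectively.

Under $\mathsf{A}(s,j)$ monitor $s$ receives his equilibrium signals, so he plays his equilibrium actions. Moreover, all deviations that send $Y_{t,j}$ to monitor $i$ give him the same sequence of signals, hence the same action at stage $t$. Denote this action by $a^j_{i,t}$. It is measurable with respect to
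\[
\mathcal{G}_t=\sigma\bigl(\omega,\ U_{t',j'}:\ t'<t,\ j'\ge0\bigr).
\]
For each deviation, let $\Delta_t$ be the conditional expectation given $\mathcal{G}_t$ of the sender's stage payoff under the deviation, minus her equilibrium stage payoff. Then $\Delta_t=O(1)$ and $\avg{\Delta}\le\eps$.

\smallskip\noindent\emph{Step 3: the monitors follow the run.}
Say that $a^j_{i,t}$ is \emph{correct} if stage $t$ is regular, $\tau(a^j_{i,t})=m_t$, and, in case $m_t\ne0$, the announcement is $\ell_j$. We claim that for both monitors and every $j$,
\begin{equation}\label{eq:correct}
\text{the events ``$a^j_{i,t}$ is not correct'' have weight } O_j(\eps).
\end{equation}
We use induction on $j$. Fix $s$. Let $\Delta^{\mathsf A}$ and $\Delta^{\mathsf S}$ be the gains of $\mathsf{A}(s,j)$ and $\mathsf{S}(s,j)$, and put
\[
Z_t=\Delta^{\mathsf A}_t\quad\text{if } j=0,\qquad\qquad Z_t=\Delta^{\mathsf S}_t+2\ell_j\Delta^{\mathsf A}_t\quad\text{if } j\ge1 .
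\]
Then $\avg{Z}\le(1+2L)\eps$. Let $E_t$ be the event that stage $t$ is regular and, if $j\ge1$, that $a^{j-1}_{s,t}$ is correct. By Step 1 and the induction hypothesis, its complement has weight $O_j(\eps)$. On $E_t$ there are three cases for $a=a^j_{\bs,t}$.

If $\tau(a)\ne m_t$, the sender receives $2$ under either deviation and at most $1$ in equilibrium. So $Z_t\ge1$.

If $\tau(a)=m_t=0$, both monitors abstain. So $Z_t=0$, and $a$ is correct.

If $\tau(a)=m_t\ne0$, then $k_t=o$, so the sender uses the signals of Step 2. The source announces the label of his signal, and the bets have conditional mean zero. Hence $\rho$ has conditional mean zero. If $b$ is the announcement in $a$, we get $\Delta^{\mathsf A}_t=\ell_j-b$ and $\Delta^{\mathsf S}_t=b^2-\ell_j^2$. Therefore
\[
Z_t=L-b\quad\text{if } j=0,\qquad\qquad Z_t=(b-\ell_j)^2\quad\text{if } j\ge1 .
\]

In all cases $Z_t\ge1_{\{a\text{ is not correct}\}}$ on $E_t$. Since $Z$ is bounded, this proves \eqref{eq:correct} for monitor $\bs$, and $s$ was arbitrary.

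\smallskip\noindent\emph{Step 4: the checks.}
Let $\ell_j=1$ and consider $\mathsf{C}(1,j)$. Suppose that $a^j_{1,t}$ and $a^0_{2,t}$ are correct. If $m_t\ne0$, both audits succeed and $\Delta_t=\chi(z^j,m_t)$. If $m_t=0$, then $\Delta_t=0\ge\chi(z^j,0)$. Using \eqref{eq:correct}, and the fact that $\chi(z^j,\cdot)$ is affine, we find
\[
\chi(z^j,\avg{m})=\avg{\chi(z^j,m)}\le O_j(\eps).
\]
Combine this with \eqref{eq:path} and let $\eps\to0$ for each fixed $j$. The limit $x$ lies in $Q$ and satisfies every inequality in \eqref{eq:K}.
\end{proof}

\subsection{Deterrence in the One-Shot Game}\label{sec:oneshot}
We now suppose that the sender uses a mixed action $\theta$ on $A_3$, and that monitor $i$ knows only the $i$-th marginal $\mu_i$ of $\theta$.

For a distribution $\mu$ on $Y$, let $\mu[\ell]$ be the probability of the label $\ell$. Let $v(\mu)$ and $\Psi(\mu)$ be the means of $v$ and $\Psi$. Define
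\begin{gather*}
\dist(\mu)=\inf_{j\ge0}\bigl(1-\mu[\ell_j]+|v(\mu)-z^j|\bigr),\qquad
\mix(\mu)=1-\max_\ell\mu[\ell],\qquad \err(\mu)=|\Psi(\mu)|,\\
p(\mu)=\min\bigl\{1,\ \bigl(\dist(\mu)-4\mix(\mu)-4\err(\mu)\bigr)^+\bigr\}.
\end{gather*}
The first three quantities measure the distance from the run, the mixing of labels, and the failure of the instructions. Note that $\dist(\mu)\le d+1$.

The \emph{response to $\mu$} consists of an announcement and a bet. For the announcement, the monitor draws a label $\ell$ with probability $\mu[\ell]$. If $\ell\in\{0,L\}$ he announces $\ell$. Otherwise he announces $L-1$ with probability $p(\mu)$, and $\ell$ with the remaining probability. His bet is a sign vector $\xi$ with $\langle\xi,\Psi(\mu)\rangle=\err(\mu)$.

Fix $x\in K$. Suppose that the monitors make a common random proposal with mean $x$ and respond to $\mu_1$ and $\mu_2$. Let the proposal, the two responses and $k\sim\theta$ be independent. Write $\Phi(\theta)=\E[\varphi]$ and $R(\theta)=\E[\rho]$, so that the sender's expected payoff is $x_3+\Phi(\theta)-BR(\theta)$. Explicitly,
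\begin{equation}\label{eq:R}
R(\theta)=\sum_{k=(y_1,y_2)}\theta(k)\sum_{i\text{ audited by }k}\PP\bigl(b_i\ne\ell(y_i)\bigr)+\err(\mu_1)+\err(\mu_2)\ \ge0 .
\end{equation}

\begin{prop}\label{prop:oneshot}
For every $\theta$ we have $\Phi(\theta)\le BR(\theta)$.
\end{prop}

Say that two actions of the sender are in the same \emph{class} if they have the same kind, the same source, and the same label at the source. We first treat a single class, and then bound the cost of mixing classes.

\begin{lemm}\label{lem:step}
If $\theta$ is supported on one class of steps, with source $s$, then $p(\mu_{\bs})\le12\dist(\mu_s)$.
\end{lemm}

\begin{proof}
We may assume that $\dist(\mu_s)<1$. Since $\mu_s$ carries a single label, only indices $j$ for which $\ell_j$ is that label matter in the infimum defining $\dist(\mu_s)$. Fix such a $j$ and put $\delta=|v(\mu_s)-z^j|$ and $e=\err(\mu_{\bs})$. It suffices to prove $p(\mu_{\bs})\le12\delta$.

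Let $(\ell,u,v)$ have law $\mu_{\bs}$. By the definition of a step, $\ell\in S(\ell_j)$ and $\E[u]=v(\mu_s)$. Let $W$ be the event $\ell\ne\ell_{j+1}$, and let $\beta=\PP(W)$. Summing the blocks of $\Psi$ gives $|\E[v]-\E[F_\ell(u)]|\le e$. On $W$ the vectors $F_\ell(u)$ and $F_{\ell_{j+1}}(u)$ are at distance $2$. The map $F_{\ell_{j+1}}$ is affine and $3$-Lipschitz. Hence $|\E[v]-z^{j+1}|\le e+2\beta+3\delta$, and
\begin{equation}\label{eq:dist-next}
\dist(\mu_{\bs})\le3\beta+3\delta+e .
\end{equation}

If $S(\ell_j)$ is a single label, then $\beta=0$. Suppose that it is a test of register $r$. If $z^j_r\le1/3$, the wrong map is $3u_r-2$, and
\[
0\le\E[v_r1_W]\le3\E[u_r1_W]-2\beta+e\le1+3\delta-2\beta+e .
\]
If $z^j_r\ge2/3$, the wrong map is $3u_r$. Since $\E[u_r1_W]\ge\beta-\E[1-u_r]$, we have
\[
\beta\ge\E[v_r1_W]\ge3\E[u_r1_W]-e\ge3\beta-1-3\delta-e .
\]
In both cases $\beta\le1-\beta+3\delta+e$. Only two labels occur, so $\mix(\mu_{\bs})=\min\{\beta,1-\beta\}$, and therefore $\beta\le\mix(\mu_{\bs})+3\delta+e$. This bound also holds when $\beta=0$. Substituting it into \eqref{eq:dist-next} gives
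\[
\dist(\mu_{\bs})\le3\mix(\mu_{\bs})+4e+12\delta ,
\]
and hence $p(\mu_{\bs})\le12\delta$.
\end{proof}

\begin{lemm}\label{lem:class}
If $\theta$ is supported on one class, then $\Phi(\theta)\le12N^3R(\theta)$.
\end{lemm}

\begin{proof}
Let $s$ be the source. For a class of anchors, $\Phi(\theta)=\E[\ell(y_{\bs})]-\E[b_{\bs}]\le0$, because a response only replaces labels by larger numbers.

For a class of steps or checks, $\mu_s$ carries a single label $\ell\ne0$, so $\mix(\mu_s)=0$. We claim that
\begin{equation}\label{eq:dist-R}
\dist(\mu_s)\le NR(\theta).
\end{equation}
If $\ell=L$, then $\dist(\mu_s)\le|v(\mu_s)-z^0|=\err(\mu_s)\le R(\theta)$. If $\ell\ne L$, the audit of the source fails with probability $p(\mu_s)$, so $R(\theta)\ge p(\mu_s)+\err(\mu_s)$. When $p(\mu_s)<1$ this gives $\dist(\mu_s)\le p(\mu_s)+4\err(\mu_s)\le4R(\theta)$. When $p(\mu_s)=1$ it gives $\dist(\mu_s)\le d+1\le NR(\theta)$. This proves \eqref{eq:dist-R}.

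For steps, Lemma \ref{lem:step} yields
\[
\Phi(\theta)=\E[b_{\bs}^2]-\E[\ell(y_{\bs})^2]\le L^2p(\mu_{\bs})\le12N^2\dist(\mu_s).
\]
For checks, $\Phi(\theta)=\chi(v(\mu_s),x)$. The function $\chi(\cdot,x)$ is $2$-Lipschitz, and it is nonpositive at every $z^j$ with $\ell_j=1$, because $x\in K$. So $\Phi(\theta)\le2\dist(\mu_s)$ if $\dist(\mu_s)<1$. Otherwise $\Phi(\theta)\le n\le N\dist(\mu_s)$. In each case \eqref{eq:dist-R} completes the proof.
\end{proof}

\begin{lemm}\label{lem:mix}
For every $\theta$, some class has probability at least $1-2R(\theta)$.
\end{lemm}

\begin{proof}
Let $k=(y_1,y_2)$ and $k'=(y_1',y_2')$ be such that $\ell(y_i)=\ell(y_i')$ for every monitor $i$ audited by $k$ or by $k'$. We claim that they are in the same class. If together they audit both monitors, their pairs of labels agree, and the pair determines the class. Otherwise each is an anchor or a step, with the same source and the same label at the source. That label is $0$ for anchors and nonzero for steps, so the classes agree again.

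Now draw $k$ and $k'$ independently from $\theta$, and let $w$ be the largest probability of a class. They are in different classes with probability at least $1-w$. By the claim and symmetry,
\[
1-w\le2\sum_{k=(y_1,y_2)}\theta(k)\sum_{i\text{ audited by }k}\bigl(1-\mu_i[\ell(y_i)]\bigr).
\]
A response announces a number $\ell\ne L-1$ with probability at most $\mu_i[\ell]$. By \eqref{eq:R}, the right-hand side is at most $2R(\theta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:oneshot}]
The functions $\dist$, $\mix$ and $\err$ are Lipschitz in $\mu$ with constants $d+1$, $1$ and $d+2$. So $p$ is $5N$-Lipschitz, and the law of the announcement is $11N$-Lipschitz. It follows that the joint law of $(k,b_1,b_2)$ is $23N$-Lipschitz in $\theta$. Since $|\varphi|\le N^2$, the function $\Phi$ is $23N^3$-Lipschitz. By \eqref{eq:R}, the function $R$ is $48N$-Lipschitz.

Let $\theta'$ be $\theta$ conditioned on a class of largest probability. Lemma \ref{lem:mix} gives $|\theta-\theta'|\le4R(\theta)$. Applying Lemma \ref{lem:class} to $\theta'$, we obtain
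\[
\Phi(\theta)\le12N^3R(\theta')+92N^3R(\theta)\le\bigl(12N^3(1+192N)+92N^3\bigr)R(\theta)\le BR(\theta).\qedhere
\]
\end{proof}

\subsection{Deterrence in the Repeated Game}\label{sec:dynamic}
In the repeated game the sender may change her frequencies over time, and the monitors must estimate them without communicating. The device lets them do so at a common time scale that she does not know. The estimate below is a version of the local repetition lemma \cite{Drucker,FKT}, and we include its proof.

\begin{prop}\label{prop:lower}
We have $K\subseteq C(G)$.
\end{prop}

\begin{proof}
Fix $x\in K$. Divide time into consecutive blocks. A block of \emph{order} $h$ has length $h^h$, and for $h=2,3,\ldots$ we use $(h+1)^{h+1}$ blocks of order $h$. For $0\le q\le h$, cut a block of order $h$ into consecutive \emph{$q$-cells} of length $h^q$. For $q<h$, the \emph{parent} of a $q$-cell is the $(q+1)$-cell containing it.

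The device draws proposals $m_t\in\{-1,1\}^n$ with mean $x$. For each block of order $h$ it also draws a level $q$, uniformly in $\{0,\ldots,h-1\}$. All draws are independent. They are sent to both monitors before stage $1$, and the other players receive nothing.

The sender always plays $o$. At stage $t$ each monitor proposes $m_t$ and plays the response to an estimate $\mu$, using fresh randomization. Consider the $q$-cell containing $t$, where $q$ is the level of the current block. If it is the first cell of its parent, $\mu$ is the point mass at the null signal. Otherwise $\mu$ is the empirical distribution of the monitor's signals in the preceding $q$-cell.

On the path all announcements are $0$, and the expected payoff is $x$ at every stage. A monitor cannot gain by deviating, since he affects only his own penalty, which is already zero.

The sender has no information, so it suffices to consider a deviation to a deterministic sequence of actions. Let $D$ be the maximum of $|\varphi-B\rho|$. Fix a block of order $h$, its level $q$, and a $q$-cell that is not the first of its parent. Let $\theta$ be the empirical distribution of her actions in this cell, and let $\hat\theta$ be that of the preceding cell. The monitors' estimates are exactly the marginals of $\hat\theta$. Against their responses, her average expected payoff in the cell is linear in $\theta$. By Proposition \ref{prop:oneshot} it is at most $x_3$ when $\theta=\hat\theta$. Her average gain in the cell is therefore at most $D|\theta-\hat\theta|$. In the first cell of a parent it is at most $D$.

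Choose a stage uniformly in the block, and let $\theta^q$ be the empirical distribution of her actions in the $q$-cell containing it. The sequence $\theta^h,\theta^{h-1},\ldots,\theta^0$ is a martingale with values in the simplex. Its increments are orthogonal, so in the Euclidean norm
\[
\sum_{q=0}^{h-1}\E\bigl[\|\theta^q-\theta^{q+1}\|_2^2\bigr]\le1 .
\]
By the Cauchy--Schwarz inequality, the average over $q$ of $\E|\theta^q-\theta^{q+1}|$ is at most $\sqrt{|A_3|/h}$. The distance between the distributions of two cells with the same parent is at most the sum of their distances to the distribution of the parent. Her expected gain per stage in the block is thus at most
\[
D\Bigl(\frac1h+2\sqrt{\frac{|A_3|}{h}}\Bigr).
\]
This tends to $0$, uniformly over deviations. The length of the current block is negligible compared with the elapsed time, so $x$ is a uniform equilibrium payoff.
\end{proof}

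\subsection{The Mediator}\label{sec:mediator}
A mediator lets the monitors warn each other, and the inequalities defining $K$ then play no role.

\begin{prop}\label{prop:mediator}
We have $M(G)=Q$.
\end{prop}

\begin{proof}
A monitor can abstain at every stage while sending the reports that his equilibrium strategy would have sent. Step 1 of the proof of Proposition \ref{prop:upper} therefore still applies, and \eqref{eq:path} gives $M(G)\subseteq Q$.

Conversely, let $x\in Q$. The mediator sends the monitors independent common proposals with mean $x$. The monitors always make these proposals, choose their bets uniformly at random, and report their signals. The sender plays $o$. The monitors announce $0$ until one of them reports a nonnull signal, after which the mediator tells both to announce $L-1$ forever.

The payoff is $x$. A monitor cannot change the other's proposals and has no penalty on the path, so he cannot gain. The first action of the sender other than $o$ is reported. At each later stage an audit fails and the bets have mean zero, so her expected payoff is at most $x_3+N^2-B<x_3$. She can thus gain in at most one stage.
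\end{proof}

\subsection{The Universality Theorem}
We can now state the main result.

\begin{thm}\label{thm:main}
Let $n\ge3$, and let $K$ be a closed convex set with $0\in K\subseteq[-1,1]^n$. There is a finite $n$-player game $G$ with deterministic signals such that
\[
C(G)=\Cext(G)=K\qquad\text{and}\qquad M(G)=[-1,1]^n .
\]
Moreover, either of the following can be required.
\begin{enumerate}
\item[(a)] The action sets and signal functions depend only on $n$, and the payoffs are $g'+\alpha g''$, where $g'$ and $g''$ depend only on $n$ and $\alpha\in[0,1]$ depends on $K$.
\item[(b)] If $K$ is effective, the payoffs are integers and $G$ is computed from an algorithm listing half-spaces that define $K$.
\end{enumerate}
\end{thm}

\begin{proof}
Take a program from part (a) or part (b) of Lemma \ref{lem:program}, and let $G$ be the associated game. Propositions \ref{prop:upper} and \ref{prop:lower} give $K\subseteq C(G)\subseteq\Cext(G)\subseteq K$, and Proposition \ref{prop:mediator} gives $M(G)=Q$. The game is written down explicitly from the program, without using its run. Its payoffs are affine in $z^0$, and they are integers when $z^0\in\{0,1\}^d$. This proves (a) and (b).
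\end{proof}

\section{Classification and Computability}\label{sec:consequences}

\subsection{The Possible Payoff Sets}
Theorem \ref{thm:main} shows that Lemma \ref{lem:convex} lists all the restrictions that hold in general.

\begin{cor}\label{cor:class}
Let $n\ge3$. A set $K\subseteq\R^n$ equals $C(G)$ for some finite $n$-player game with deterministic signals if and only if it is nonempty, compact and convex. If $K$ is also effective, then $G$ can be chosen with rational payoffs if and only if $K$ contains a rational point. The same statements hold for $\Cext$.
\end{cor}

\begin{proof}
Necessity in the first statement is Lemma \ref{lem:convex}. For sufficiency, choose $x^0\in K$ and an integer $\kappa\ge1$ with $(K-x^0)/\kappa\subseteq Q$. Apply Theorem \ref{thm:main} to this set, and replace the payoff function $g$ by $x^0+\kappa g$. If $K$ is effective and $x^0$ is rational, part (b) of the theorem gives rational payoffs.

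Conversely, the one-shot correlated equilibria of a game with rational payoffs form a nonempty rational polytope. Repeating a vertex of this polytope, independently at each stage, gives a rational point of $C(G)$.
\end{proof}

\subsection{Undecidability}
The effective part of the theorem rules out algorithms, including approximate ones.

\begin{cor}\label{cor:undecidable}
No algorithm, given a three-player game with integer payoffs and deterministic signals, can distinguish between the two cases
\[
C(G)=\Cext(G)=M(G)=[-1,1]^3\qquad\text{and}\qquad C(G)=\Cext(G)=\{0\},\quad M(G)=[-1,1]^3 .
\]
In particular, it is undecidable whether a given integer vector belongs to $C(G)$, and whether $C(G)=M(G)$. The largest correlated equilibrium payoff of a player cannot be computed with error less than $1/2$.
\end{cor}

\begin{proof}
Given a Turing machine, list the inequalities $\pm x_i\le1$ at every step $h$. Add the inequalities $\pm x_i\le0$ if the machine has halted within $h$ steps. The resulting set is $\{0\}$ if the machine halts and $[-1,1]^3$ otherwise. By Theorem \ref{thm:main}(b), distinguishing the two cases would solve the halting problem.
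\end{proof}

\subsection{Examples}
Corollary \ref{cor:undecidable} leaves open the possibility that each individual game has a simple payoff set. The following examples exclude this. By Theorem \ref{thm:main}(b), each is realized by a three-player game with integer payoffs.

First, the Euclidean unit ball of $\R^3$ is effective. So the payoff set need not be a polytope, even though the signals are deterministic.

Second, the points of $Q$ with $x_3=0$, $0\le x_2\le x_1$ and
\[
x_2\ge\Bigl(\frac1h+\frac1{h+1}\Bigr)x_1-\frac1{h(h+1)}\qquad\text{for all } h\ge1
\]
form an effective set whose extreme points are $0$ and $(1/h,1/h^2,0)$, $h\ge1$. The extreme points of a semialgebraic convex set form a semialgebraic set, which cannot be countably infinite. So the payoff set need not be semialgebraic.

Third, let $H\subseteq\{1,2,\ldots\}$ be the halting set and put $\varrho=1-\sum_{e\in H}4^{-e}$. This number is the limit of a computable nonincreasing sequence of rationals, so the segment $[0,\varrho]\times\{0\}^2$ is effective. The digits of $\varrho$ determine $H$. Hence there is a single game in which the best correlated equilibrium payoff of player $1$ is not a computable real number.

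\section{Conclusion}\label{sec:conclusion}
The descriptions of Lehrer and of Renault and Tomala cannot be combined into one for correlated equilibria of general repeated games. With three players every nonempty compact convex set occurs, and the set cannot be computed from the game. The obstruction appears in a very simple monitoring structure: one player is observed, two players observe her, and no other information passes between the players. Proposition \ref{prop:mediator} shows that, in these games, the difficulty disappears once the two observers can exchange warnings through a mediator.

\subsection{Further Questions}
We do not know whether $C(G)$ is effective for every game with rational payoffs. If it is, Corollary \ref{cor:class} also classifies the payoff sets of such games completely.

Our upper bound covers discounted and finitely repeated games, but the equilibria of Proposition \ref{prop:lower} are only approximate at any fixed horizon. We have not determined the limit of the exact discounted equilibrium payoffs of these games.

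Finally, Proposition \ref{prop:oneshot} and the repeated-game argument use the fact that the monitors' observations are independent of the other actions and exactly reveal their own coordinate of the sender's action. It would be useful to know whether universality persists when all signal profiles have positive probability, and which conditions on the signals restore a finite description.

\end{document}
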